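\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\B{\mathcal B}
\newcommand\St{\mathcal S}
\newcommand\Nn{\mathcal N}
\newcommand\MM{\mathsf M}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\xb{\overline{x}}
\newcommand\eps{\epsilon}
\newcommand\hgt{\operatorname{ht}}
\newcommand\wt{\operatorname{wt}}
\newcommand\diag{\operatorname{diag}}
\newcommand\im{\operatorname{Im}}

\begin{document}

\title{Real zeros and hydrodynamics of tropical vertex models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every simple Lie group we prove that the principal minors of a totally nonnegative loop have only real zeros, with signs alternating along the Dynkin diagram. The same holds for the monodromy matrices of the $A^{(1)}_{n-1}$ and $D^{(1)}_n$ tropical vertex models. We deduce the hydrodynamic limit of these models, and of their reductions to $A^{(2)}_{2n-1}$ and $C^{(1)}_n$, for deterministic or random positive boundary data. The limit is determined by a convex variational problem. It solves the equations of generalized hydrodynamics with one species of solitons for each node of the finite Dynkin diagram.
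\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $x$ and $y$ be vectors with positive entries indexed by $\Z/n\Z$. The discrete Toda equation
\begin{equation}\label{eq:toda}
x_iy_i=x'_iy'_i,\qquad \frac1{x_i}+\frac1{y_{i+1}}=\frac1{x'_i}+\frac1{y'_{i+1}}
\end{equation}
has a subtraction-free solution $(x',y')=R(x,y)$ which exchanges the levels $\ell(x)=x_1\cdots x_n$ and $\ell(y)$. This is the tropical $R$ of type $A^{(1)}_{n-1}$, now also called the geometric $R$-matrix. Eq.~\eqref{eq:toda} can be written as
\begin{equation}\label{eq:MM}
M(x,z)M(y,z)=M(x',z)M(y',z)
\end{equation}
with an $n$ by $n$ Lax matrix $M$. Kuniba, Okado, Takagi and Yamada found the $D^{(1)}_n$ analogue in \cite{KOTY1}. In \cite{KOTY2} they put $R$ on every vertex of the square lattice, named the resulting deterministic system the tropical vertex model, and obtained its soliton solutions from tau functions.

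A basic question about any vertex model is how it looks on a large scale. Suppose that general data are prescribed on the west and north sides of an $N$ by $N$ square. One then expects a dense gas of solitons in the interior. For integrable systems such gases are predicted to follow generalized hydrodynamics \cite{El,BCDF,CDY,S}, a closed system of equations for the densities of the conserved quantities. In higher rank there should be one species of solitons for each node of the Dynkin diagram, as in the nested Bethe ansatz; see \cite{KMP} for a box-ball system. In this paper we prove that the tropical vertex models have such a limit.

Let us describe the answer for type $A$. Multiply the Lax matrices along a path from the southwest corner to the point $NP$, where $P=(s,t)\in[0,1]^2$. Let $Q_a(z)$ be the numerator of the $a$-th leading principal minor of the product. All the zeros of $Q_a$ are real and have the sign $(-1)^a$. Give each of them the mass $1/N$, and call the resulting measure $\mu_a^P$. Define $\mu^P_0$ likewise from the inverse levels met by the path, and put
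\begin{equation}\label{eq:U}
U^P_a=\sum_{b\ge1}C_{ab}\,p[\mu^P_b]-\delta_{a1}\,p[\mu_0^P],\qquad
p[\mu](z)=\int\log|z-w|\,d\mu(w),
\end{equation}
where $C$ is the Cartan matrix. We assume that the levels stay in a compact interval and that one positive conserved quantity is $O(N)$. We show that if the measures converge on the boundary as $N\to\infty$, then they converge everywhere. The limit is singled out by the following rule, which holds for \emph{every} pair of points $P,P'$:
\begin{equation}\label{eq:order}
\mu_a^P\le\mu_a^{P'}\quad\text{on the set where}\quad U_a^P<U_a^{P'}.
\end{equation}
Its infinitesimal form
\begin{equation}\label{eq:ghd}
\partial_sU_a\;\partial_t\mu_a=\partial_tU_a\;\partial_s\mu_a
\end{equation}
is the equation of generalized hydrodynamics. The same statements hold for $D^{(1)}_n$. Neither randomness nor smoothness of the data is required.

There is no self-adjoint operator at hand to make the zeros real. We prove their reality by a deformation argument which works for any simple group. It also gives a result of independent interest: the principal minors of every totally nonnegative loop, in every untwisted affine type, are real-rooted. For $SL_n$ this belongs to the circle of results in \cite{GK,LP,KOS}, which rest on ordinary totally positive matrices or on planar graphs, and we claim no novelty there. To our knowledge it is new for the types that cannot be reduced to $SL_n$, such as $D_n$ and $E_{6,7,8}$.

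Hydrodynamic limits of integrable systems have been proved for hard rods \cite{BDS} and for the box-ball system \cite{CS}. The closest work is the recent theorem of Aggarwal and Nicoletti \cite{AN} on the Toda lattice; see also \cite{A}. These are systems of rank one. We know of no earlier result for a system of higher rank with continuous variables. Our proof of \eqref{eq:order} shows that $|U_a^P-U_a^{P'}|$ is the Lyapunov exponent of a $2$ by $2$ matrix, and hence subharmonic. The use of subharmonicity of Lyapunov exponents is classical \cite{CrSi}. For smooth solutions, \eqref{eq:order} is the known integration of \eqref{eq:ghd} along characteristics \cite{DSY}. The variational problem that we obtain is of the kind introduced in \cite{LL,DM}, with the matrix of interactions familiar from Nikishin systems \cite{GRS}.

Here is the plan. Section \ref{sec:R} recalls the models. Section \ref{sec:S} introduces Stieltjes loops and shows that they can be multiplied. In Section \ref{sec:zeros} we prove the reality of zeros, Theorems \ref{th:loop} and \ref{th:mono}. Section \ref{sec:long} contains estimates for long products of Lax matrices. The hydrodynamic limit and its equation are Theorems \ref{th:main} and \ref{th:ghd} in Section \ref{sec:hydro}. Calculations that depend on the type are collected in Appendix \ref{app:A}, and three facts on potentials in Appendix \ref{app:B}.

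\section{Tropical vertex models}\label{sec:R}

\subsection{Lax matrices}
We write $e_{ij}$ for the matrix units. All the coordinates in $\B$ are positive real numbers.

For $A^{(1)}_{n-1}$ $(n\ge2)$ let $\B=\{x=(x_1,\dots,x_n)\}$, $r=n-1$ and $h=k_0=n$. With $F_a(c)=1+ce_{a+1,a}$ and $Z=e_{1n}$, put
\begin{gather*}
\ell(x)=x_1\cdots x_n,\qquad \Theta(x)=\sum_i\frac1{x_i},\\
A=\diag(x_1,\dots,x_n)F_{n-1}(x_{n-1})\cdots F_1(x_1),\\
M(x,z)=(A^{-1}-zZ)^{-1}=A+\frac{z}{1-z\ell}AZA .
\end{gather*}

For $D^{(1)}_n$ $(n\ge4)$ let $\B=\{x=(x_1,\dots,x_n,\xb_{n-1},\dots,\xb_1)\}$, $r=n$, $h=2n-2$ and $k_0=2$. Let $F_a(c)=1+c(e_{a+1,a}+e_{2n+1-a,2n-a})$ for $a<n$, $F_n(c)=1+c(e_{n+1,n-1}+e_{n+2,n})$ and $Z=e_{1,2n}$. Put
\begin{gather*}
\ell(x)=x_1\cdots x_n\xb_{n-1}\cdots\xb_1,\qquad
\Theta(x)=\sum_{i<n}\Bigl(\frac1{x_i}+\frac1{\xb_i}\Bigr)+\frac1{x_n}\Bigl(\frac1{x_{n-1}}+\frac1{\xb_{n-1}}\Bigr),\\
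d(x)=\diag(x_1/\xb_1,\dots,x_{n-1}/\xb_{n-1},x_n,1/x_n,\xb_{n-1}/x_{n-1},\dots,\xb_1/x_1),\\
A=F_1(\xb_1)\cdots F_{n-2}(\xb_{n-2})F_n(\xb_{n-1})\,d(x)\,F_{n-1}(x_{n-1})\cdots F_1(x_1),\\
M(x,z)=A+\frac{z}{1-z\ell}AZA-zZ .
\end{gather*}
The factors of $A$ preserve a symmetric bilinear form for which $Z$ is self-adjoint. The Lax matrix of \cite[\S3.1]{KOTY1} is $(1-z\ell)M$.

We use the following properties of the tropical $R$ from \cite{KOTY1}, in both types. It maps $\B\times\B$ to itself, and $(x',y')=R(x,y)$ satisfies $\ell(x')=\ell(y)$, $\ell(y')=\ell(x)$ and \eqref{eq:MM}.

Let $\hgt(i)=i-1$ for $i\le n$ and $\hgt(i)=i-2$ for $i>n$. Put $z=\zeta^h$ and $\Gamma=\diag(\zeta^{\hgt(i)})$. Define $\hat M=-\zeta\,\Gamma M\Gamma^{-1}$ in type $A$ and $\hat M=-\Gamma M\Gamma^{-1}$ in type $D$. We fix $K_0\ge1$. The letter $K$ denotes constants which depend on $K_0$ and on the type, and which may change from line to line. Norms are Euclidean operator norms.

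\begin{lemma}\label{lem:inf}
As $\zeta\to\infty$ one has $\hat M=\sigma+M_1(x)\zeta^{-1}+O(\zeta^{-2})$, where $\sigma$ is a fixed permutation matrix with $\sigma^{k_0}=1$. The entries of $M_1(x)$ add up to $\Theta(x)$ in type $A$ and to $2\Theta(x)$ in type $D$. If $K_0^{-1}\le\ell(x)\le K_0$, then $\Theta(x)\ge1/K$, the coordinates of $x$ and their inverses are at most $K\Theta(x)^K$, and
\[
\|\hat M-\sigma\|\le K\Theta(x)^K/|\zeta|\qquad(|z|\ge 2K_0).
\]
\end{lemma}

This is checked in Appendix \ref{app:A}. The coefficient of $\zeta^{-1}$ in \eqref{eq:MM}, written in terms of $\hat M$, now gives
\begin{equation}\label{eq:Theta}
\Theta(x)+\Theta(y)=\Theta(x')+\Theta(y').
\end{equation}

\subsection{Configurations}
Take $N$ horizontal and $N$ vertical lines. A \emph{configuration} assigns an element of $\B$ to every edge so that $R(x,y)=(x',y')$ at each vertex, where $x,y,x',y'$ lie to the west, north, south and east of it. The values on the $2N$ west and north boundary edges are arbitrary, and they determine the rest.

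Label the faces by $\{0,\dots,N\}^2$, with the coordinates increasing to the east and to the north. A \emph{path} goes from face to face by steps to the east or north. By \eqref{eq:MM} and \eqref{eq:Theta}, the ordered product of $M$ and the sum of $\Theta$ over the edges crossed by a path depend only on its endpoints.

\section{Stieltjes loops}\label{sec:S}

In this section $G$ is any simply connected simple complex group, of rank $r$. Fix Chevalley generators $X_{\pm\alpha_a}$ and the corresponding real structure. Put $E_a(c)=\exp(cX_{\alpha_a})$ and $F_a(c)=\exp(cX_{-\alpha_a})$. Let $\Nn_\pm$ be the maximal unipotent subgroups, $T_{>0}$ the positive part of the torus, and $\rho^\vee$ the sum of the fundamental coweights. We write $\alpha_a=\sum_bC_{ab}\omega_b$. Choose signs $\eps_a=\pm1$ which are opposite at adjacent nodes, and set
\[
J_a=\eps_a\,(0,\infty).
\]

Let $(\pi_a,V_a)$ be the fundamental representations, with highest weight vectors $v_a$. Let $\hat G\supset G$ be the group of tuples $g=(g_a)=(s_a\pi_a(\gamma))$ with $\gamma\in G$ and $s_a\in\C^\times$. It has the characters $L_a=\prod_bs_b^{C_{ab}}$. Denote by $m_a(g)$ the $2$ by $2$ block of $g_a$ belonging to the weight vectors $v_a$, $X_{-\alpha_a}v_a$. Its upper left entry $Q_a(g)$ is the $a$-th \emph{principal minor}. We define $\chi_a^\pm$ and $Y_a$ by
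\begin{equation}\label{eq:m}
m_a=Q_a\begin{pmatrix}1&0\\ \chi_a^-&1\end{pmatrix}
\begin{pmatrix}1&0\\0&Y_a^{-1}\end{pmatrix}
\begin{pmatrix}1&\chi_a^+\\0&1\end{pmatrix}.
\end{equation}
If no $Q_a$ vanishes, then $g=n_-Dn_+$ with $n_\pm\in\Nn_\pm$ and $D$ diagonal. In that case $\chi^\pm_a$ is the $X_{\pm\alpha_a}$-component of $\log n_\pm$, and $Y_a$ is the value of $\alpha_a$ on $D$. Hence (cf.\ \cite{FZ})
\begin{equation}\label{eq:det}
Y_a=L_a^{-1}\prod_bQ_b^{C_{ab}},\qquad \det m_a=L_a\prod_{b\ne a}Q_b^{-C_{ab}}.
\end{equation}

By an \emph{admissible loop} we mean a tuple $g(z)$ of real polynomial matrices such that
\begin{itemize}
\item $g(z)\in\hat G$ for $z=0$ and for all but finitely many $z$;
\item $Q_a(0)>0$ and $L_a(0)>0$;
\item $L_a$ is a polynomial with all its zeros in $-J_a$.
\end{itemize}
At a simple zero $w$ of $Q_a$ put $c_w^\pm=\pm w^{-1}\operatorname{res}_w\chi_a^\pm$. Evaluating $\det m_a$ at $w$, we get
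\begin{equation}\label{eq:cc}
w^2Q_a'(w)^2\,c_w^+c_w^-=\det m_a(w).
\end{equation}
An admissible loop is a \emph{Stieltjes loop} if, for every $a$, the zeros $w$ of $Q_a$ are simple, lie in $J_a$ and have $c^-_w>0$. This is a condition on the vectors $g_av_a$ alone. By \eqref{eq:det} it implies $\det m_a>0$ on $J_a$, and so $c_w^+>0$ as well.

Let $d_a=\deg g_a$, and let $g[\infty]$ be the tuple of the leading coefficients. An admissible loop is \emph{regular} if $g[\infty]\in\hat G$ and no $Q_a(g[\infty])$ vanishes. It is \emph{triangular} if in addition $g(0)$ is lower triangular and $g[\infty]$ is upper triangular. Products of triangular loops are triangular. Let $\St$ be the set of triangular Stieltjes loops. It contains $T_{>0}$.

\begin{lemma}[Deformation]\label{lem:deform}
Consider a continuous family of regular loops of constant degrees, parametrized by an interval. If one member is a Stieltjes loop, then so are all.
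\end{lemma}

\begin{proof}
The Stieltjes property is open, since simple real zeros of real polynomials stay simple and real. To see that it is closed, let $g$ be a limit of Stieltjes members. Since $\deg Q_a=d_a$ and $Q_a(0)\ne0$, the zeros of each $Q_a(g)$ lie in $J_a$. By \eqref{eq:det}, $\det m_a(g)$ has no zero in $J_a$. So the two entries of the first column of $m_a(g)$ are coprime, and each zero of $Q_a$ is a pole of $\chi_a^-$ of the same order. For a Stieltjes member one has
\[
\chi_a^-=\chi_a^-(\infty)+\sum_w\frac{c_w^-}{1-z/w},
\]
whence $\eps_a\im\chi_a^-\ge0$ in the upper half-plane. This inequality passes to $g$. It forces the poles to be simple with $c_w^->0$.
\end{proof}

Let $\mathsf T$ be the anti-automorphism of $\hat G$ which fixes the diagonal elements and exchanges $E_a(c)$ with $F_a(c)$.

\begin{proposition}[Semigroup property]\label{pr:semi}
The set $\St$ is closed under multiplication. It is also closed under $g\mapsto g^*$, where $g^*_a(z)=(-\eps_az)^{d_a}g_a(1/z)^{\mathsf T}$.
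\end{proposition}

\begin{proof}
Let $g,\tilde g\in\St$. Letting $z\to\infty$ along $J_a$ in $Y_a=Q_a^2/\det m_a$, we see that $Y_a(g[\infty])>0$. Fix a large integer $m$ and consider the triangular loops
\[
f_\eta(z)=g(z)\,\eta^{-\rho^\vee}\tilde g(\eta^mz)\,\eta^{\rho^\vee}\qquad(0<\eta\le1)
\]
of degrees $d_a+\tilde d_a$. Let $\tilde D$ and $D$ be the diagonal parts of $\tilde g(0)$ and $g[\infty]$. As $\eta\to0$, the $a$-th components satisfy
\[
f_\eta(z)\to g(z)\tilde D,\qquad
\eta^{md_a}\,\eta^{\rho^\vee}f_\eta(\eta^{-m}z)\,\eta^{-\rho^\vee}\to z^{d_a}D\tilde g(z).
\]
For small $\eta$, the first limit provides $d_a$ simple real zeros of $Q_a(f_\eta)$ near those of $Q_a(g)$. The second provides $\tilde d_a$ more, which after multiplication by $\eta^m$ are near those of $Q_a(\tilde g)$. These are all the zeros. They have $c_w^->0$, because the diagonal factors multiply $\chi_a^-$ by positive constants. So $f_\eta\in\St$ for small $\eta$, and $f_1=g\tilde g\in\St$ by Lemma \ref{lem:deform}.

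As for $g^*$, the zeros of $Q_a$ and $L_a$ are inverted and $Q_a(g^*(0))>0$. From $Y_a(g[\infty])>0$ we get $L_a(g^*(0))>0$. Finally $\chi_a^-(g^*(z))=\chi_a^+(g(1/z))=\sum_wc_w^+/(1-zw)$.
\end{proof}

The next lemma will be applied to loops that are not regular.

\begin{lemma}\label{lem:sturm}
Let $g$ be a Stieltjes loop with $g(0)$ lower triangular, and let $f=gF_a(c)$ with $c>0$. Suppose that $\deg Q_a(f)\le\deg Q_a(g)+1$, and that $Q_a(f)>0$ far out on $-J_a$. Then $f$ is a Stieltjes loop.
\end{lemma}

\begin{proof}
For $b\neq a$ we have $f_bv_b=g_bv_b$. Since $\chi_a^+(g(0))=0$, the assumptions give
\[
\phi:=\frac{Q_a(f)}{Q_a(g)}=1+c\chi_a^+(g)=1+c\sum_w\frac{c_w^+z}{z-w}-\eps_a\lambda z
\]
with $\lambda\ge0$. The zeros of $Q_a(f)$ are those of $\phi$. Unless $\phi=1$, the function $-\eps_a\phi$ maps the upper half-plane into itself. So its zeros are real and simple, with $\eps_a\phi'<0$ there. They lie in $J_a$, since $\phi\ge1$ on the rest of the real line. Now $\chi_a^+(f)=(1-1/\phi)/c$ shows that $c_w^+>0$ at these zeros. As $\det m_a$ is unchanged, \eqref{eq:cc} gives $c_w^->0$.
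\end{proof}

\section{Reality of zeros}\label{sec:zeros}

\subsection{Totally nonnegative loops}
We keep $G$ arbitrary. Let $\theta$ be the highest root and $X_\theta$ a real root vector. The following construction uses the zeros and residues as free parameters, as is done for monopole spaces in \cite{FKMM}.

\begin{lemma}\label{lem:exist}
There is a loop $g=n_-Dn_+$ in $\St$ such that $D(0)=n_+(0)=1$, all $\chi_a^-(0)$ are positive, and the derivative $n_+'(0)$ has a nonzero $X_\theta$-component.
\end{lemma}

\begin{proof}
Take distinct points $w\in\C^\times$, each with a node $a=a(w)$ and numbers $c_w^\pm$. Put
\[
E_w=E_{a}\Bigl(\frac{c_w^+z}{z-w}\Bigr),\qquad F_w=F_a\Bigl(\frac{c_w^-}{1-z/w}\Bigr).
\]
There are unique rational maps $n_\pm:\mathbb P^1\to\Nn_\pm$, holomorphic off these points, such that $E_w^{-1}n_+$ and $n_-F_w^{-1}$ are holomorphic at $w$ and $n_+(0)=n_-(\infty)=1$. Indeed, one solves this problem modulo the successive terms of the lower central series. Each step only prescribes the principal parts and one value of a vector-valued rational function. The solution is rational in the $w$ and polynomial in the $c_w^\pm$.

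Add one more point $w$, with node $a$ and $c_w^+=c$. At $c=0$ the function $n_+^{-1}\partial_cn_+$ vanishes at $z=0$ and has its only pole at $w$. Computing the principal part, we find that it equals $\frac z{z-w}\operatorname{Ad}(n_+(w)^{-1})X_{\alpha_a}$. Therefore, as $w\to0$,
\[
\partial_c\,n_+'(0)\big|_{c=0}=-w^{-1}X_{\alpha_a}+[n_+'(0),X_{\alpha_a}]+O(w).
\]
By induction on the height, each root component of $n_+'(0)$ is nonzero for some data. Points with $c_w^+=0$ have no effect on $n_+$. Hence the $X_\theta$-component is a nonzero rational function of the data as soon as every node has sufficiently many points.

Let $\sum d_a\alpha_a^\vee$ be a large multiple of $2\rho^\vee$. Choose $d_a$ generic points in $J_a$ with node $a$, and generic $c_w^+>0$. Let $Q_a=\prod(1-z/w)$ be the product over these points. Choose polynomials $L_a$ of degree $\sum_bC_{ab}d_b$ with $L_a(0)=1$ and generic zeros in $-J_a$. Define $Y_a$ and $c_w^->0$ by \eqref{eq:det} and \eqref{eq:cc}. Let $D$ act on the weight space $\omega_a-\sum k_b\alpha_b$ of $V_a$ as $Q_a\prod Y_b^{-k_b}$.

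The finite poles of $g=n_-Dn_+$ can only be at the points $w$. Near such a point, $D=\psi(z)^{\alpha_a^\vee}D_1(z)$, where $\psi^2=Y_a$, $\psi$ has a simple zero, and $D_1$ is holomorphic and commutes with $E_a$ and $F_a$. A computation in $SL_2$ shows that \eqref{eq:cc} is exactly the condition for $F_w\psi^{\alpha_a^\vee}E_w$ to be holomorphic at $w$. So $g$ is polynomial. Since each $Y_a$ has a finite nonzero limit at infinity, $g$ is triangular. Finally $\chi_a^-=\sum c_w^-/(1-z/w)$, summed over the points with node $a$, so $g\in\St$.
\end{proof}

Put $F_0(c)=\exp(czX_\theta)$ and $E_0(c)=\exp(cz^{-1}X_\theta^{\mathsf T})$. Following Lusztig's definition \cite{L}, we call \emph{totally nonnegative loop} any finite product of elements of $T_{>0}$ and of $E_i(c)$, $F_i(c)$ with $0\le i\le r$ and $c\ge0$. We recall from \cite{L} that the products which involve only $1\le i\le r$ lie in $\Nn_-T_{>0}\Nn_+$. In particular their principal minors are positive.

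\begin{theorem}[Real zeros in all types]\label{th:loop}
For one of the two choices of the signs $\eps_a$, depending only on $X_\theta$, the following holds for all totally nonnegative loops $g$ and all $a$. Unless the Laurent polynomial $Q_a(g)$ is identically zero, its zeros in $\C^\times$ lie in $J_a$, and $\eps_a\im\chi_a^-\ge0$ in the upper half-plane.
\end{theorem}

If $E_0$ does not occur in $g$, then $Q_a(g(0))>0$ and the exception does not arise.

\begin{proof}
Take $g$ from Lemma \ref{lem:exist}. Replacing $z$ by $-z$ and every $\eps_a$ by $-\eps_a$ if necessary, we may assume that the $X_\theta$-component $c_0$ of $n_+'(0)$ is positive. Put $c_a=\chi_a^-(0)$. For $\tau_0,\dots,\tau_r>0$ define $\tau\in T_{>0}$ and $\lambda>0$ by $\tau^{-\alpha_a}=\tau_a$ and $\lambda\tau^\theta=\tau_0$. Then $\tau g(\lambda z)\tau^{-1}\in\St$.

This operation multiplies the Taylor coefficient of $z^kX_{-\beta}$ in $\log n_-$ by $\lambda^k\tau^{-\beta}$. It multiplies that of $z^kX_\beta$ $(k\ge1)$ in $\log n_+$ by $\lambda^{k-1}\tau_0\tau^{\beta-\theta}$. Fix $\tau_i$ and let all the other $\tau_j$ tend to $0$. Then $\lambda\to0$, and
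\[
\tau g(\lambda z)\tau^{-1}\to F_i(\tau_ic_i)
\]
locally uniformly in $z$. So every $F_i(c)$ with $c>0$ is a limit of elements of $\St$. Applying $*$, we obtain every $E_i(c)$ as a limit on $\C^\times$, after dividing the components by monomials in $z$. By Proposition \ref{pr:semi} every totally nonnegative loop is a limit of this kind. The assertion follows from Hurwitz's theorem on $\C\setminus\overline{J_a}$.
\end{proof}

\subsection{Monodromy matrices}
We return to Section \ref{sec:R}, with $G=SL_n$ or $Spin_{2n}$ and $\eps_1=-1$. In type $A$ we let $GL_n$ act on $V_a=\Lambda^a\C^n$.

The lower left entry of $A$ is $\ell$, so $\Pi_+=ZA/\ell$ is a projector. In type $D$ so is its adjoint $\Pi_-=A^{-1}Z/\ell$, and $\Pi_+\Pi_-=\Pi_-\Pi_+=0$. With $H=\Pi_+$ in type $A$ and $H=\Pi_+-\Pi_-$ in type $D$, we get
\[
M=A\,(1-z\ell)^{-H}.
\]
The matrix $H$ is upper triangular, with diagonal $(1,0,\dots,0)$ or $(1,0,\dots,0,-1)$. Thus $Hv_a=\kappa_av_a$, where $\kappa_a=1/2$ at the two spin nodes and $\kappa_a=1$ otherwise. All the eigenvalues of $H$ on $V_a$ lie in $\kappa_a-\Z_{\ge0}$. We lift $A$ to the spin group through its factorization and set
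\[
\MM(x)_a=\ell^{-\kappa_a}\,\pi_a(A)\,(1-z\ell)^{\kappa_a-H}.
\]
This is an admissible loop, whose $L_a$ is a positive multiple of $(1-z\ell)^{\delta_{a1}}$. It satisfies
\begin{equation}\label{eq:Mv}
\MM(x)_av_a=\ell^{-\kappa_a}\pi_a(A)v_a .
\end{equation}
Eq.~\eqref{eq:MM} holds for $\MM$. At the spin nodes the sign is fixed by $Q_a(0)>0$.

A \emph{monodromy matrix} is a product $g=\MM(x^1)\cdots\MM(x^k)$ whose length $k$ is divisible by $k_0$. With $\hat g=\hat M(x^1)\cdots\hat M(x^k)$ and $d_a=k(C^{-1})_{a1}$, the definitions give
\begin{equation}\label{eq:ghat}
g_a=\pm z^{d_a}\prod_{j=1}^k\Bigl(1-\frac1{z\ell(x^j)}\Bigr)^{\kappa_a}\,\pi_a(\Gamma^{-1}\hat g\,\Gamma).
\end{equation}
By Lemma \ref{lem:inf}, $\hat g=1+O(\zeta^{-1})$. Since $\Gamma^{-1}\hat g\,\Gamma$ is a rational function of $z=\zeta^h$ and $0\le\hgt(i)\le h$, it has an upper unitriangular limit at infinity. So $g$ is triangular of degrees $d_a$, and $Q_a$ and $L_a$ have leading coefficients $\pm1$.

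\begin{lemma}\label{lem:base}
Every monodromy matrix of length $k_0$ is a Stieltjes loop.
\end{lemma}

We derive this from Lemma \ref{lem:sturm} in Appendix \ref{app:A}. Together with Proposition \ref{pr:semi} it yields

\begin{theorem}\label{th:mono}
Every monodromy matrix of type $A^{(1)}_{n-1}$ or $D^{(1)}_n$ belongs to $\St$. In particular its minor $Q_a$ has $k(C^{-1})_{a1}$ zeros, all simple and contained in $J_a$.
\end{theorem}

\section{Estimates for long products}\label{sec:long}

Let $N\ge2$. An \emph{$N$-product} is a monodromy matrix whose factors satisfy $K_0^{-1}\le\ell(x^j)\le K_0$ and $\sum_j\Theta(x^j)\le K_0N$. Its length is at most $KN$.

\begin{lemma}\label{lem:growth}
There is $\delta>0$ such that every $N$-product $g$ has the following properties.
\begin{enumerate}
\item The coefficients of $z^{d_a}$ and $z^{d_a-1}$ in $g_a$ have norm at most $N^K$.
\item On any compact subset of $\C$ one has $\|g_a(z)\|\le e^{KN}$, with $K$ depending on the subset.
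\item For $\lambda\ge2K_0$, at most $KN\lambda^{-\delta}$ zeros of $Q_a$ exceed $\lambda$ in modulus.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{lem:inf} and the inequality $\log(1+u)\le Ku^{1/K}$ give $\log\|\hat M(x)\|\le K\Theta(x)|z|^{-\delta}$ for $|z|\ge2K_0$, with some $0<\delta<1$. In this region \eqref{eq:ghat} therefore implies
\[
\|g_a\|\le K|z|^{d_a+K}\exp(KN|z|^{-\delta}),\qquad |Q_a|\le|z|^{d_a}\exp(KN|z|^{-\delta}).
\]
For the second bound note that $Q_a$, or its square at a spin node, comes from an ordinary principal minor, on which $\Gamma$ has no effect. Cauchy's estimate on $|z|=2K_0N^{1/\delta}$ gives (1), and the maximum principle gives (2). At $z=-\eps_a\lambda$ we have $|Q_a|/|z|^{d_a}=\prod_w(1+|w|/\lambda)$, which gives (3).
\end{proof}

The \emph{counting function} of a real-rooted polynomial is the number of its zeros in $(-\infty,\lambda]$, as a function of $\lambda$.

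\begin{lemma}\label{lem:shift}
Let $\Psi(c,z)$ be a real polynomial of degree at most $m$ in $c$. Suppose that for $0\le c\le1$ it has constant degree in $z$ and only real zeros, which are simple if $0<c<1$. Then the counting functions of $\Psi(0,z)$ and $\Psi(1,z)$ differ by at most $m$. If their zeros lie in $[-\Lambda,\Lambda]$, the corresponding monic polynomials $\Psi_0$, $\Psi_1$ satisfy
\[
\Bigl|\log\Bigl|\frac{\Psi_1(z)}{\Psi_0(z)}\Bigr|\Bigr|\le m\int_{-\Lambda}^\Lambda\frac{d\lambda}{|z-\lambda|}.
\]
\end{lemma}

\begin{proof}
Let $\lambda$ be a zero of neither $\Psi_0$ nor $\Psi_1$. As $c$ varies, the number of zeros below $\lambda$ changes only when $\Psi(c,\lambda)=0$, and then by at most one. This happens at most $m$ times. The second assertion follows on integrating by parts.
\end{proof}

\begin{proposition}\label{pr:est}
Let $f,g$ be monodromy matrices.
\begin{enumerate}
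\item The counting functions of $Q_a(gf)$ and $Q_a(g)Q_a(f)$ differ by at most a constant that depends only on the type.
\end{enumerate}
Suppose further that $gf$ is an $N$-product, and fix $z\notin\R$. With $K$ depending also on $z$, one has
\begin{enumerate}\setcounter{enumi}{1}
\item $N^{-K}\le\bigl|Q_a(gf)/(Q_a(g)Q_a(f))\bigr|\le N^K$,
\item $\|g_a\|\le N^K|Q_a(g)|$, and hence $|\chi_a^\pm(g)|\le N^K$ and $|Y_a(g)|\ge N^{-K}$,
\item $|\chi_a^-(gf)-\chi_a^-(g)|\le N^K|Y_a(g)|^{-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider $\Psi(c,z)=c^{\langle\omega_a,\rho^\vee\rangle}Q_a(g\,c^{-\rho^\vee}f)$. It is a polynomial of bounded degree in $c$, it equals $Q_a(g)Q_a(f)$ at $c=0$, and its leading coefficient in $z$ is $\pm1$. For $c>0$ the loop $g\,c^{-\rho^\vee}f$ lies in $\St$. So Lemma \ref{lem:shift} gives (1). The zeros of $Q_a$ all have the same sign, so Lemma \ref{lem:growth} (1) bounds them by $N^K$. This gives (2).

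For (3) take a reduced word $i_1\cdots i_m$ of the longest element of the Weyl group, and put
\[
u=E_{i_1}(b_1)\cdots E_{i_m}(b_m),\qquad \tilde u=F_{i_1}(\tilde b_1)\cdots F_{i_m}(\tilde b_m).
\]
Let all the parameters lie in $[0,N^{-K_1}]$ with $K_1$ large. Then $ug\tilde u$ is admissible, since up to positive scalars its value at $0$ is totally nonnegative. By Lemma \ref{lem:growth} (1) it is regular, with $1/2\le|Q_a(ug[\infty]\tilde u)|\le2$. By Lemma \ref{lem:deform} it is a Stieltjes loop, and its zeros are again bounded by $N^K$. Multiply all the parameters by $c\in[0,1]$ and apply Lemma \ref{lem:shift}. The result is
\[
|Q_a(ug(z)\tilde u)|\le N^K|Q_a(g(z))|.
\]
Now $Q_a(ug(z)\tilde u)$ is a polynomial of bounded degree in the parameters. By interpolation the inequality extends, with a larger $K$, to parameters in $[0,1]$. For these the vectors $\tilde uv_a$ span $V_a$, and likewise on the dual side. This bounds $\|g_a\|$. The bounds on $\chi_a^\pm$ and $Y_a$ follow from \eqref{eq:m}.

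For (4) write $g=n_-Dn_+$ and $f=\tilde n_-\tilde D\tilde n_+$. The entries of the vectors $\tilde n_-v_b=f_bv_b/Q_b(f)$ generate the coordinate ring of $\Nn_-$. So $\|\tilde n_-\|\le N^K$ by (3), and similarly $\|n_+\|\le N^K$. We have
\[
\chi_a^-(gf)-\chi_a^-(g)=Y_a(g)^{-1}\chi_a^-(n_+\tilde n_-),\qquad
Q_a(n_+\tilde n_-)=\frac{Q_a(gf)}{Q_a(g)Q_a(f)}.
\]
The second quantity is the denominator of $\chi_a^-(n_+\tilde n_-)$, and (2) bounds it from below.
\end{proof}

The next proposition compares two faces that need not be joined by a path. Put $\Omega_a=\C\setminus(-\overline{J_a})$, a domain which contains $J_a$.

\begin{proposition}[Subharmonicity]\label{pr:sub}
Let $gf=\tilde g\tilde f$, where the four factors are monodromy matrices and both sides are $N$-products. Then there is a subharmonic function $\Phi\ge0$ on $\Omega_a$ which is $O(N)$ locally uniformly and satisfies
\[
\Phi(z)=\bigl|\log|Y_a(g)|-\log|Y_a(\tilde g)|\bigr|+O(\log N)\qquad\text{for each }z\notin\R.
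\]
\end{proposition}

\begin{proof}
Put $W=m_a(g)^{-1}m_a(\tilde g)$ and $\Phi=\log(\|W\|^2/|\det W|)$. By \eqref{eq:det} and Theorem \ref{th:mono}, the two determinants $\det m_a$ are monic up to sign, of degree $O(N)$, and have no zeros in $\Omega_a$. So $W$ is holomorphic and invertible there, and $\Phi$ is subharmonic. The same facts and Lemma \ref{lem:growth} (2) give $\Phi=O(N)$.

Let $z\notin\R$. By \eqref{eq:m} and Proposition \ref{pr:est} (3), $W$ differs from
\[
\begin{pmatrix}1&0\\ Y_a(g)\bigl(\chi_a^-(\tilde g)-\chi_a^-(g)\bigr)&Y_a(g)/Y_a(\tilde g)\end{pmatrix}
\]
only by a scalar and by unipotent factors of norm at most $N^K$ on the two sides. Apply Proposition \ref{pr:est} (4) to both factorizations. It bounds the lower left entry by $N^K(1+|Y_a(g)/Y_a(\tilde g)|)$. Hence, up to powers of $N$, the norm is that of the diagonal part.
\end{proof}

\section{Hydrodynamic limit}\label{sec:hydro}

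Suppose that a configuration is given for each $N$ divisible by $k_0$. To $P=(s,t)\in[0,1]^2$ we attach the face $k_0(\lfloor Ns/k_0\rfloor,\lfloor Nt/k_0\rfloor)$. We write $P\le P'$ for the componentwise order. In that case $g^{P,P'}$ denotes the monodromy matrix of a path between the two faces, and $g^P=g^{(0,0),P}$. Put
\[
\mu_a^{P,N}=\frac1N\sum_{Q_a(g^P(w))=0}\delta_w\quad(1\le a\le r),\qquad
\mu_0^{P,N}=\frac1N\sum_j\delta_{1/\ell(x^j)},
\]
where the last sum runs over the factors of $g^P$. Define $U_a^{P,N}$ from these measures by \eqref{eq:U}. By \eqref{eq:det},
\begin{equation}\label{eq:UY}
U_a^{P,N}=N^{-1}\log|Y_a(g^P)|.
\end{equation}
We parametrize the west and north sides by $P(y)=(0,y)$ for $0\le y\le1$ and $P(y)=(y-1,1)$ for $1\le y\le2$. Our assumptions concern the boundary data only.
\begin{itemize}
\item[(H1)] On the $2N$ boundary edges the levels lie in $[K_0^{-1},K_0]$, and the sum of $\Theta$ is at most $K_0N$.
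\item[(H2)] The measures $\mu_a^{P(y),N}$ converge weakly for $0\le a\le r$ and $0\le y\le2$.
\end{itemize}
We shall see that under (H1) every sequence has a subsequence satisfying (H2). The level is constant along each line of the lattice. So $\mu_0^{P,N}$ converges for every $P$, to $\mu_0^{(s,t)}=\mu_0^{(0,t)}+\mu_0^{(s,1)}-\mu_0^{(0,1)}$. We regard these measures $\mu_0^P$ as given.

\subsection{Macroscopic states}
A \emph{macroscopic state} is a family of positive measures $\mu_a^P$ on $\overline{J_a}$ $(1\le a\le r,\ P\in[0,1]^2)$ with the following properties, where $U_a^P$ is defined by \eqref{eq:U}.
\begin{itemize}
\item[(M1)] $\mu_a^{(s,t)}$ has mass $(C^{-1})_{a1}(s+t)$ and integrates $\log(1+|w|)$.
\item[(M2)] If $P\le P'$, then $\mu_a^P\le\mu_a^{P'}$, and $U_a^P\le U_a^{P'}$ on $\C\setminus\R$.
\item[(M3)] For all $P,P'$ one has $\mu_a^P\le\mu_a^{P'}$ on $\{w\in J_a\mid U_a^P(w)<U_a^{P'}(w)\}$.
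\end{itemize}
Conditions (M1) and (M2) imply $U_a^P\ge0$. By Lemma \ref{lem:bounded} the measures then have no atoms, and $U^P_a$ is locally bounded and subharmonic on $\Omega_a$, with $\Delta U_a^P=4\pi\mu_a^P$. Taking vertical limits, we see that the inequality in (M2) also holds on $J_a$.

The boundary values of a state define measures $\varrho_a$ and functions $\varphi_a$ on $J_a\times[0,2]$ by
\[
\varrho_a(\,\cdot\times[0,y])=\mu_a^{P(y)},\qquad \varphi_a(w,y)=U_a^{P(y)}(w).
\]
Fix $P=(s,t)$. Consider the tuples of measures $0\le\vartheta_a\le\varrho_a$ of masses $(C^{-1})_{a1}(s+t)$, and let $\nu_a$ be the projection of $\vartheta_a$ to $J_a$. Put
\begin{equation}\label{eq:var}
\mathcal E_P(\vartheta)=-\frac12\sum_{a,b}C_{ab}\int p[\nu_b]\,d\nu_a+\int p[\mu_0^P]\,d\nu_1+\sum_a\int\varphi_a\,d\vartheta_a .
\end{equation}
By Lemma \ref{lem:bounded} all the integrals converge absolutely.

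\begin{proposition}[Variational formula]\label{pr:var}
For a macroscopic state, $\mathcal E_P$ attains its minimum, and every minimizer has $\nu_a=\mu_a^P$. In particular a macroscopic state is determined by its boundary values.
\end{proposition}

\begin{proof}
First we show that the nondecreasing function $\varphi_a(w,\cdot)$ is continuous for $w\in J_a$. Let $y<y'$ and $\eta_b=\mu_b^{P(y')}-\mu_b^{P(y)}$. Then
\[
0\le\varphi_a(w,y')-\varphi_a(w,y)\le2\int\log(|w|+|w'|)\,d\eta_a(w')+\sum_b|p[\eta_b](w)|,
\]
where $b$ runs over the neighbours of $a$, together with $0$ if $a=1$. These $\eta_b$ live on $-J_a$. So every integrand on the right is integrable for the corresponding measure at $P(2)$, which dominates $\eta$. The masses of $\eta$ are $O(y'-y)$, hence the right side tends to $0$ with $y'-y$.

Let $\vartheta_a^<$ and $\vartheta_a^\le$ be the restrictions of $\varrho_a$ to $\{\varphi_a<U_a^P\}$ and $\{\varphi_a\le U_a^P\}$. We claim that their projections satisfy
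\begin{equation}\label{eq:sandwich}
\nu_a^<\le\mu_a^P\le\nu_a^\le .
\end{equation}
Let $y_m(w)$ be the largest multiple of $2^{-m}$ in $[0,2]$ with $\varphi_a(w,y_m(w))<U_a^P(w)$, or $0$ if there is none. By (M3), $\mu_a^{P(y)}\le\mu_a^P$ on the set $\{y_m=y\}$. So the restriction of $\varrho_a$ to $\{y<y_m(w)\}$ has projection at most $\mu_a^P$. By the continuity just proved, these sets increase to $\{\varphi_a<U_a^P\}$, up to the null set $\{y=2\}$. This proves the first inequality. The same argument, started from $y=2$, shows that the restriction of $\varrho_a$ to $\{\varphi_a>U_a^P\}$ has projection at most $\mu_a^{P(2)}-\mu_a^P$. This is the second one.

By \eqref{eq:sandwich} there is a function $0\le\psi_a(w)\le1$ such that $\vartheta_a=\vartheta_a^<+\psi_a(\vartheta_a^\le-\vartheta_a^<)$ projects to $\mu_a^P$. Let $\tilde\vartheta$ be any competitor, and put $\eta_a=\tilde\nu_a-\mu_a^P$. Then
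\[
\mathcal E_P(\tilde\vartheta)-\mathcal E_P(\vartheta)
=\sum_a\int(\varphi_a-U_a^P)\,d(\tilde\vartheta_a-\vartheta_a)-\frac12\sum_{a,b}C_{ab}\int p[\eta_b]\,d\eta_a .
\]
The first term is nonnegative by the choice of $\vartheta$. The $\eta_a$ have mass zero and $C$ is positive definite. So by Lemma \ref{lem:energy} the second term is positive unless all $\eta_a$ vanish.
\end{proof}

\begin{remark}
Formula \eqref{eq:var} has the shape of the ultradiscrete tau function of \cite{KSY}, which is an extremum of the charge over the subsets of a rigged configuration. Here $\varrho$ takes the place of the configuration, $\varphi$ that of the riggings, and $-\log|w-w'|$ that of the kernel $\min(i,j)$.
\end{remark}

\subsection{Convergence}
We can now prove the main result on the vertex models.

\begin{theorem}[Hydrodynamic limit]\label{th:main}
Consider the $A^{(1)}_{n-1}$ or $D^{(1)}_n$ tropical vertex model under {\rm(H1)} and {\rm(H2)}. Then $\mu_a^{P,N}$ converges weakly for every $a$ and every $P\in[0,1]^2$. The limit is the unique macroscopic state with the given boundary values, and it is obtained by minimizing \eqref{eq:var}. Moreover, for $P\le P'$ and $z\notin\R$,
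\[
\lim_{N\to\infty}\frac1N\log\|g_a^{P,P'}(z)\|=p[\mu_a^{P'}-\mu_a^P](z).
\]
\end{theorem}

\begin{proof}
By \eqref{eq:Theta} and (H1), every $g^{P,P'}$ is an $N$-product. Let $P\le P'$. By Proposition \ref{pr:est} (1), the distribution function of $\mu_a^{P',N}-\mu_a^{P,N}$ is within $O(1/N)$ of that of a positive measure of mass $O(|P'-P|+1/N)$. So the distribution functions of $\mu_a^{P,N}$ are Lipschitz in $P$ up to $O(1/N)$. The measures are tight by Lemma \ref{lem:growth} (3). Hence every subsequence has a further subsequence along which they converge for all $P$.

Consider such a limit. The tail bound in Lemma \ref{lem:growth} (3) gives (M1) and the convergence of the potentials on $\C\setminus\R$. Condition (M2) follows from Proposition \ref{pr:est} (1)--(3) and \eqref{eq:UY}. For arbitrary $P,P'$ we have
\[
g^Pg^{P,(1,1)}=g^{P'}g^{P',(1,1)}.
\]
By Proposition \ref{pr:sub}, $|U_a^P-U_a^{P'}|$ is almost everywhere the limit of a locally bounded sequence of subharmonic functions on $\Omega_a$. Therefore
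\begin{equation}\label{eq:entropy}
\Delta|U_a^P-U_a^{P'}|\ge0\quad\text{on }\Omega_a
\end{equation}
as a distribution, and Lemma \ref{lem:kato} gives (M3).

By Proposition \ref{pr:var} the limit does not depend on the subsequence. The last assertion follows from Proposition \ref{pr:est} (2) and (3).
\end{proof}

\subsection{Generalized hydrodynamics}
The derivatives $\rho_a=\partial_s\mu_a^P$ and $j_a=\partial_t\mu_a^P$ are the local densities of zeros carried by the vertical and the horizontal edges. If time runs southward, $j_a$ is the current of $\rho_a$. Put
\[
\gamma_a=\sum_{b\ge1}C_{ab}\,p[\rho_b]-\delta_{a1}p[\rho_0],\qquad
\tilde\gamma_a=\sum_{b\ge1}C_{ab}\,p[j_b]-\delta_{a1}p[j_0].
\]

\begin{theorem}[Hydrodynamic equation]\label{th:ghd}
For the limit in Theorem \ref{th:main}, the weak derivatives $\rho_a$ and $j_a$ exist as positive measures at almost every $P$, and $\gamma_a,\tilde\gamma_a\ge0$. They satisfy
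\begin{equation}\label{eq:GHD}
\partial_t\rho_a=\partial_sj_a,\qquad \gamma_a\,j_a=\tilde\gamma_a\,\rho_a\qquad(1\le a\le r).
\end{equation}
The first equation holds in the sense of distributions, and the second as measures on $J_a$ for almost every $P$.
\end{theorem}

\begin{proof}
By (M1) and (M2), $\int\psi\,d\mu_a^P$ is Lipschitz in $P$ for bounded $\psi$. By Lemma \ref{lem:growth} (3), $\int|w|^{\delta/2}d\mu_a^P$ is finite, and it is monotone in $P$. Let $\psi$ run over a countable dense subset of $C_0(\R)$. At almost every $P$ all these functions have finite partial derivatives. There the difference quotients of $\mu^P_a$ in $s$ and in $t$ are positive measures with bounded moments of order $\delta/2$, and they converge weakly. This defines $\rho_a$ and $j_a$, and the first equation is the equality of mixed derivatives.

Fix such a point $(s,t)$. The potentials of the difference quotients converge off $\R$. They are bounded in $L^2_{\rm loc}(\C)$, so they also converge in $L^1_{\rm loc}(\C)$. Thus $\gamma_a,\tilde\gamma_a\ge0$ by (M2), and these functions are locally bounded on $\Omega_a$ by Lemma \ref{lem:bounded}. For $\xi>0$ apply \eqref{eq:entropy} to the points $(s+\xi\eta,t)$ and $(s,t+\eta)$, divide by $\eta$, and let $\eta\downarrow0$. We obtain $\Delta|\xi\gamma_a-\tilde\gamma_a|\ge0$. By Lemma \ref{lem:kato},
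\[
j_a\le\xi\rho_a\ \text{ on }\{\tilde\gamma_a<\xi\gamma_a\},\qquad
j_a\ge\xi\rho_a\ \text{ on }\{\tilde\gamma_a>\xi\gamma_a\}.
\]
Let $\xi$ run over the positive rationals. Then $j_a=(\tilde\gamma_a/\gamma_a)\rho_a$ where $\gamma_a>0$, and $\rho_a=0$ where $\gamma_a=0<\tilde\gamma_a$. This is the second equation.
\end{proof}

Suppose that the vertical and horizontal lines have constant levels $1/k$ and $1/l$, and that $j_a=v^{\rm eff}_a\rho_a$. Then the second equation in \eqref{eq:GHD} says that, $\rho_a$-almost everywhere,
\begin{multline*}
\sum_bC_{ab}\int\log|w-w'|\,\bigl(v^{\rm eff}_a(w)-v^{\rm eff}_b(w')\bigr)\,d\rho_b(w')\\
=\delta_{a1}\bigl(v^{\rm eff}_a(w)\log|w-k|-\log|w-l|\bigr).
\end{multline*}
This is the equation for the effective velocities in generalized hydrodynamics, with the phase shift $C_{ab}\log|w-w'|$ between solitons of species $a$ and $b$.

\begin{remark}
Conversely, a classical solution must be the limit. Suppose that $\mu_a^P=\beta_a(P,w)\,dw$ satisfies (M1) and (M2). Suppose also that, for almost every $w$, the functions $\beta_a$ and $U_a$ are $C^1$ in $P$, satisfy \eqref{eq:ghd}, and have $\partial_sU_a,\partial_tU_a>0$. Each level set of $U_a$ in the square is then an arc or a point, and $\beta_a$ is constant on it. It meets the boundary path, along which both functions are nondecreasing. So $\beta_a$ is a nondecreasing function of $U_a$, which gives (M3).
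\end{remark}

\subsection{Random boundary data}
Let $\wt_a(x)=\log Y_a(A)$ be the logarithmic weight of $x\in\B$. In type $A$ it is $\log(x_a/x_{a+1})$. Let $\mathbb P_y$ $(0\le y\le2)$ be probability measures on $\B$, weakly continuous in $y$ except at finitely many points. Assume that the levels lie in a fixed compact subset of $(0,\infty)$ and that $\sup_y\mathbb E_y\Theta^2<\infty$.

\begin{corollary}\label{cor:random}
Let the boundary variables be independent, the $i$-th one along the boundary path having the law $\mathbb P_{i/N}$. Then the measures $\mu_a^{P,N}$ converge in probability to a deterministic macroscopic state, which satisfies \eqref{eq:GHD}. Suppose moreover that $\mathbb E_y\wt_a\ge0$ for all $a$ and $y$. Then, summing over the factors of $g^P$,
\[
\frac1N\sum_j\wt_a(x^j)\to U_a^P(0)\quad\text{in probability}.
\]
\end{corollary}

\begin{proof}
For large $K_0$, (H1) holds with probability tending to $1$ by Chebyshev's inequality. Cut the boundary path into blocks of a fixed length $k\in k_0\Z$, and let $\psi\in C_c^1(\R)$. By Proposition \ref{pr:est} (1), $\int\psi\,d\mu_a^{P(y),N}$ equals $N^{-1}\sum\psi(w)$ up to $O(1/k+k/N)$, where $w$ runs over the zeros of $Q_a$ for the blocks preceding $P(y)$. Each block contributes a bounded continuous function of its own variables. So this expression converges in probability to a constant. Letting $k\to\infty$, we obtain (H2) in probability with deterministic limits; the case $a=0$ is the usual law of large numbers. The first assertion follows by passing to almost surely convergent subsequences, along which we argue from now on.

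The sum of the weights is $NU_a^{P,N}(0)$. So it suffices to show that $N^{-1}\log Q_a(g^P(0))\to p[\mu_a^P](0)$ for all $a$. Since the zeros are real, $Q_a(0)\le|Q_a(i\eta)|$ for $\eta>0$. Hence the upper limit is at most $p[\mu_a^P](0)$, and the corresponding bound holds for $g^{P,(1,1)}$. As $Q_a(0)$ is multiplicative, it remains to prove the opposite inequality for $P=(1,1)$.

For the monodromy matrix $f$ of a block and $0\le\eta\le1$, we have $\|f_a(i\eta)\|\ge Q_a(f(0))$. So Lemma \ref{lem:inf} gives $\bigl|\log\|f_a(i\eta)\|\bigr|\le K\sum\Theta$, summed over the block. By submultiplicativity of the norm and the law of large numbers,
\[
p[\mu_a^{(1,1)}](i\eta)\le\int_0^2\frac1k\,\mathbb E_y\log\|f_a(i\eta)\|\,dy\qquad(0<\eta\le1),
\]
where on the right the $k$ factors of $f$ are independent with law $\mathbb P_y$. Let $\eta\to0$ and then $k\to\infty$. The matrix $f_a(0)$ is a product of independent, identically distributed triangular matrices. Its Lyapunov exponent is the largest of the mean logarithms of the diagonal entries. By the assumption on $\wt$, this is attained at the highest weight. So the right side tends to $\int_0^2\mathbb E_y\log Q_a(\MM(x))|_{z=0}\,dy$, which is the limit of $N^{-1}\log Q_a(g^{(1,1)}(0))$.
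\end{proof}

\subsection{Reduction to $A^{(2)}_{2n-1}$ and $C^{(1)}_n$}
In \cite[\S6]{KOTY2} the tropical $R$ for $A^{(2)}_{2n-1}$ is defined by restricting that for $D^{(1)}_{n+1}$ to $x_{n+1}=1$. The one for $C^{(1)}_n$ is the restriction of that for $D^{(1)}_{n+2}$ to $x_{n+2}=1$, $x_1=\xb_1$. Configurations of these models are thus special configurations of type $D$. Theorems \ref{th:mono}, \ref{th:main}, \ref{th:ghd} and Corollary \ref{cor:random} apply to them as they stand, for $n\ge3$ and $n\ge2$ respectively.

\begin{remark}
Our results concern the conserved densities and their currents. We do not claim that the local statistics in the interior approach an invariant measure, nor do we treat the weights when their mean is not dominant.
\end{remark}

\appendix
\section{Calculations with Lax matrices}\label{app:A}

\begin{proof}[Proof of Lemma \ref{lem:inf}]
In type $A$ we have $M^{-1}=\diag(1/x_i)-\sum_{i<n}e_{i+1,i}-zZ$. So $\hat M=(\sigma^{-1}-\zeta^{-1}\diag(1/x_i))^{-1}$, where $\sigma^{-1}=\sum_{i<n}e_{i+1,i}+Z$. This gives the expansion.

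In type $D$ we have $AZA=(p_iq_j)$ with $p_i=A_{i1}$ and $q_j=A_{2n,j}$. Multiplying out the factorization of $A$, as in \cite[\S3.1]{KOTY1}, one finds
\begin{align*}
&p_1=x_1/\xb_1,\qquad p_i=x_1\cdots x_{i-1}(1+x_i/\xb_i)\quad(1<i<n),\\
&p_n=x_1\cdots x_n,\qquad p_{n+1}=x_1\cdots x_{n-1},\qquad p_{2n+1-i}=\ell/(\xb_1\cdots\xb_{i-1})\quad(i<n),\\
&q_i=\ell/(x_1\cdots x_{i-1})\quad(i\le n),\qquad q_{n+1}=\xb_1\cdots\xb_{n-1},\\
&q_{2n+1-i}=\xb_1\cdots\xb_{i-1}(1+\xb_i/x_i)\quad(1<i<n),\qquad q_{2n}=\xb_1/x_1.
\end{align*}
One also finds $A_{ij}=p_iq_j/\ell$ if $\hgt(i)>\hgt(j)$, and $A_{ij}=d(x)_{ij}$ otherwise. Substitute these in
\[
-M=zZ+(AZA/\ell-A)+\sum_{m\ge1}z^{-m}\ell^{-m-1}AZA .
\]
Conjugation by $\Gamma$ turns $z^me_{ij}$ into $\zeta^{mh+\hgt(i)-\hgt(j)}e_{ij}$. No positive power of $\zeta$ remains. The constant term is the permutation matrix exchanging $1\leftrightarrow2n$ and $n\leftrightarrow n+1$. The nonzero entries of $M_1$ are $p_{2n}q_2/\ell^2$, $p_{2n-1}q_1/\ell^2$ and the numbers $p_iq_j/\ell$ with $\hgt(j)=\hgt(i)+1$. They are
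\[
\frac1{x_1},\quad\frac1{\xb_1},\quad\frac1{x_i}+\frac1{\xb_i}\ \ (1<i<n),\quad
\frac1{x_n}\Bigl(\frac1{x_{n-1}}+\frac1{\xb_{n-1}}\Bigr),
\]
each taken twice.

In both types $\Theta$ is a sum of monomials, and each of them occurs in a product of $h$ of them which equals $1/\ell$. So $\Theta^h\ge1/\ell$, and each monomial lies between $\ell^{-1}\Theta^{1-h}$ and $\Theta$. This bounds the coordinates and their inverses. Finally, $\zeta(1-1/(z\ell))(\hat M-\sigma)$ is a polynomial in $\zeta^{-1}$ whose coefficients are Laurent polynomials in $x$. This gives the last estimate.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:base}]
By \eqref{eq:Mv}, $g\MM(x)$ is a Stieltjes loop if and only if $gA(x)$ is one. Positive diagonal factors on the right do not affect this property. So we may attach the factors $F_a$ of each $A(x)$ one at a time, and we only need to check the two assumptions of Lemma \ref{lem:sturm} at each step. Note that attaching $F_a$ changes no $Q_b$ with $b\ne a$.

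\emph{Type $A$.} Each $F_a$ occurs once in $A(x)$. After its occurrence in the $k$-th factor, $Q_a$ is a positive multiple of $Q_a(\MM(x^1)\cdots\MM(x^k))$. Since $\det M=\ell/(1-z\ell)$, Jacobi's identity shows that this is a positive multiple of the principal minor of $M(x^k)^{-1}\cdots M(x^1)^{-1}$ on the indices $a+1,\dots,n$.

Conjugate by $\diag((-1)^i)$ and expand this minor by the Cauchy--Binet formula. Its terms are the histories of $n-a$ particles on distinct sites of $\Z/n\Z$. In each of $k$ steps every particle stays or advances by one site, and the occupied set is $\{a+1,\dots,n\}$ at the beginning and at the end. A history with $j$ jumps from $n$ to $1$ contributes a positive multiple of $((-1)^{a-1}z)^j$. Thus $Q_a>0$ on $-J_a$.

In such a history each particle ends at the starting site of its $j$-th successor. If $j\ge1$, the front particle travels at least $a+j$ sites, so $j\le k-a$. For $a<k\le n$ the value $j=k-a$ occurs: let the $j$ front particles advance at every step, and the others during the first $j$ steps. Hence $\deg Q_a=\max(0,k-a)$ for $k\le n$, and the degree grows by at most one at a time.

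\emph{Type $D$.} The minors of $\MM(x)$ are constant by \eqref{eq:Mv}, so it is a Stieltjes loop. Moving $d(y)$ to the right, write
\[
A(y)=F_1(c_1)\cdots F_{n-1}(c_{n-1})F_n(c_n)\,F_{n-2}(\tilde c_{n-2})\cdots F_1(\tilde c_1)\,d(y)
\]
with positive parameters. Let $\mathbf e_i$ be the standard basis and let $a\le n-1$. The product $F_1(c_1)\cdots F_a(c_a)$ maps $\mathbf e_i$ to $\mathbf e_i+c_i\mathbf e_{i+1}$ for $i\le a$. The span of these vectors contains $\mathbf e_1+(-1)^{a-1}c_1\cdots c_a\mathbf e_{a+1}$. On this span $A(x)^{-1}M(x)$ acts as $1+\frac z{1-z\ell}\sum_jq_je_{1j}$. Since $q_1=\ell$, the leading $a$ by $a$ minor of $M(x)F_1(c_1)\cdots F_a(c_a)$ is a positive multiple of
\[
\frac{1+(-1)^{a-1}c_1\cdots c_a\,q_{a+1}\,z}{1-z\ell}.
\]
The numerator is proportional to $Q_a$. For $a=n-1$ this holds because the minor corresponds to $Q_{n-1}Q_n$, and $Q_n$ is still constant. The node $n$ is treated like the node $n-1$, with $c_nq_{n+1}$ in place of $c_{n-1}q_n$, since $F_{n-1}$ commutes with $F_n$ and fixes $v_n$. So after the first occurrence of any $F_a$, the polynomial $Q_a$ is linear and positive on $-J_a$.

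After the second occurrence of $F_a$ $(a\le n-2)$, it is a positive multiple of $Q_a(\MM(x)\MM(y))$. Since $M(x)M(y)$ is upper unitriangular at infinity, this is a monic quadratic polynomial. So the assumptions of Lemma \ref{lem:sturm} hold again.
\end{proof}

\section{Logarithmic potentials}\label{app:B}

In Lemmas \ref{lem:bounded} and \ref{lem:energy} all measures are finite and integrate $\log(1+|w|)$.

\begin{lemma}\label{lem:bounded}
Let $\nu_a$ be positive measures on $\overline{J_a}$, and let $\nu_0$ be a positive measure with compact support in $(0,\infty)$. Suppose that $\sum_bC_{ab}\,p[\nu_b]\ge\delta_{a1}p[\nu_0]$ on $\C\setminus\R$ for all $a\ge1$. Then for $a\ge1$ one has
\[
\int\bigl|\log|z-w|\bigr|\,d\nu_a(w)\le\mathrm{const}\cdot\log(2+|z|)\qquad(z\in\C).
\]
\end{lemma}

\begin{proof}
The positive part of the logarithm obeys this bound. So it suffices to show that $p[\nu_a]$ is bounded below. The entries of $C^{-1}$ are positive, hence $p[\nu_a]\ge(C^{-1})_{a1}p[\nu_0]$. Such inequalities extend to $\R$ by monotone convergence along vertical lines. Let $\eps_a=-1$. The right side is bounded below for $\operatorname{Re}z\le0$, while $p[\nu_a](z)\ge p[\nu_a](0)$ for $\operatorname{Re}z\ge0$. If $\eps_a=1$, then $a\ne1$, and $2p[\nu_a]$ is at least the sum of the potentials at the neighbouring nodes, which have just been treated.
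\end{proof}

\begin{lemma}\label{lem:kato}
Let $u,v$ be locally bounded subharmonic functions on a plane domain with $\Delta|u-v|\ge0$. Then $\Delta v\le\Delta u$ on the set $\{v<u\}$.
\end{lemma}

\begin{proof}
We use the locality theorem of Bedford and Taylor \cite[\S4]{BT} in one variable. It states that, for locally bounded subharmonic $u$ and $v$, the measures $\Delta\max(u,v)$ and $\Delta u$ agree on the Borel set $\{v<u\}$. Since $|u-v|=2\max(u,v)-u-v$, we get $\Delta|u-v|=\Delta u-\Delta v$ there.
\end{proof}

\begin{lemma}\label{lem:energy}
Let $\eta\ne0$ be a signed measure on $\R$ of total mass zero, such that $\log|w-w'|$ is integrable for $|\eta|\otimes|\eta|$. Then $\int p[\eta]\,d\eta<0$.
\end{lemma}

\begin{proof}
This classical fact follows from $-2\log|w|=\int_0^\infty(e^{-\lambda w^2}-e^{-\lambda})\,d\lambda/\lambda$. For fixed $w$ the integrand has constant sign, so Fubini's theorem applies. The term $e^{-\lambda}$ contributes nothing, and the Gaussian kernel is strictly positive definite.
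\end{proof}

\end{document}
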